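\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Bd}{\mathbb{B}_d}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\z}{\zeta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\conj}[1]{\overline{#1}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corletter}{Corollary}
\theoremstyle{definition}
\newtheorem*{problem*}{Problem}

\begin{document}
\title{\textbf{Generalized Ces\`aro operators on the Drury--Arveson space: Helson--Szeg\H{o} weights, quasi-nilpotency and Hankel forms}}
\author{Claude}
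\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove a Helson--Szeg\H{o} theorem, with the sharp exponent, for the Drury--Arveson space, the Dirichlet space and the standard spaces between them in the unit ball of $\C^d$. It implies that the spectral radius of a generalized Ces\`aro operator $T_g$ agrees, up to the factor $\pi e$ in every dimension, with the distance from $T_g$ to the operators whose symbols are multipliers. In the scale of kernels $(1-\ip zw)^{-s}$, the resulting description of the quasi-nilpotent $T_g$ holds exactly when the kernel has the complete Pick property. We also extend the theorems of Nehari, Fefferman and Fefferman--Stein to these spaces. In particular, a Hankel form on the Drury--Arveson space is bounded if and only if its symbol satisfies a Carleson measure condition. This identifies the dual of the weak product $H^2_d\odot H^2_d$.
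\end{abstract}

\section{Introduction}

Let $\Bd$ be the unit ball of $\C^d$, $1\le d<\infty$, and let $R=\sum z_j\partial_j$ be the radial derivative. A holomorphic function $g$ on $\Bd$ induces the generalized Ces\`aro operator
$$T_gf(z)=\int_0^1 f(rz)\,Rg(rz)\,\frac{dr}{r},$$
which in the unit disk $\D$ equals $\int_0^z fg'$. We study it on the Hilbert spaces $\Hs_s$, $s\ge0$, with reproducing kernels
$$k^s(z,w)=\frac1{(1-\ip zw)^s}\quad(s>0),\qquad k^0(z,w)=\frac1{\ip zw}\log\frac1{1-\ip zw}.$$
Thus $\Hs_0$ is the Dirichlet space and $\Hs_1$ is the Drury--Arveson space $H^2_d$, which for $d=1$ is $H^2$. The space $\Hs_d$ is the Hardy space of the ball, and $s>d$ gives the standard weighted Bergman spaces. We write $\M_s$ for the multiplier algebra of $\Hs_s$. The kernel has the complete Pick property, meaning that $1-1/k^s$ is positive semidefinite, precisely when $s\le1$.

Our aim is to show that in this range the symbols of bounded operators $T_g$ are related to $\M_s$ in the way that BMOA is related to $H^\infty$.

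The link comes from the resolvent. The point $0$ always lies in the spectrum $\sigma(T_g)$. For holomorphic $y$, the equation $(I-T_g)f=y$ has exactly one holomorphic solution, namely $f=e^gh$ with $Rh=e^{-g}Ry$ and $f(0)=y(0)$. Hence, if $T_g$ is bounded on $\Hs_s$, then $1$ belongs to the resolvent set $\rho(T_g)$ if and only if
\begin{equation}\label{LP}
\|e^gh\|_s\lesssim |e^{g(0)}h(0)|+\|e^gRh\|_{s+2}\qquad\text{for all holomorphic }h.
\end{equation}
Aleman and Pel\'aez \cite{AP} showed that on $H^2$ this is the Muckenhoupt condition $|e^{2g}|\in A_\infty$. Together with the theorems of Helson--Szeg\H{o} \cite{HS} and Hunt--Muckenhoupt--Wheeden (see \cite{G}), their result gives the following.

\begin{thm}\label{classical}
Let $g\in \mathrm{BMOA}$. Then $1$ and $-1$ belong to $\rho(T_g|H^2)$ if and only if $e^g=\varphi V^\theta$, where $\varphi$ is invertible in $H^\infty$, $V$ is holomorphic with $\Re V>0$, and $0\le\theta<1/2$.
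\end{thm}

The Helson--Szeg\H{o} theorem underlies the Garnett--Jones formula \cite{GJ} for the distance in BMO to $L^\infty$. Limani and Malman used that formula to describe the quasi-nilpotent operators.

\begin{thm}[Limani and Malman \cite{LM}]\label{LMthm}
Let $g\in\mathrm{BMOA}$ and $0<p<\infty$. Then $\sigma(T_g|H^p)=\{0\}$ if and only if $g$ lies in the closure of $H^\infty$ in $\mathrm{BMOA}$.
\end{thm}

They conjectured the corresponding statement for Bergman spaces, and pointed to the lack of a Helson--Szeg\H{o} theorem as the obstacle. Limani and Nicolau \cite{LN} disproved the conjecture, and Hu and Zhou \cite{HZ} have recently described the closure of $H^\infty$ in the Bloch space by a condition which is not spectral. This leaves the question of which spaces do have a Helson--Szeg\H{o} theorem.

A second basic property of BMOA is that it is the dual of $H^1$, or equivalently the space of symbols of bounded Hankel forms on $H^2$. The Hankel form with symbol $g$ is defined on polynomials by
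$$(f_1,f_2)\mapsto\ip{f_1f_2}{g}_s .$$
The symbols of the bounded forms make up the dual of the weak product $\Hs_s\odot\Hs_s$, the usual substitute for $H^1$ (see \cite{RSd}). Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW} proved that on the Dirichlet space of the disk the form is bounded if and only if $|g'|^2dA$ is a Carleson measure for that space. See also \cite{CO}, and \cite{MV} for the earlier real-variable theorem of Maz'ya and Verbitsky. On $H^2_d$, Richter and Sunkes \cite{RS} proved that the analogous Carleson measure condition is sufficient. To our knowledge its necessity has remained open for $d\ge2$. One difficulty is that $|k^s|\simeq\Re k^s$ holds only for $s<1$, so that in $H^2_d$ the kernel cannot be replaced by its modulus.

We will rely on two results from operator theory. The first is Leech's theorem for complete Pick kernels.

\begin{thm}[\cite{BTV}; Theorem 8.57 of \cite{AM}]\label{leech}
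Let $0\le s\le1$, and let $A$ and $B$ be matrix-valued functions on $\Bd$ of sizes $p\times q$ and $p\times1$. If $(A(z)A(w)^*-B(z)B(w)^*)k^s(z,w)$ is positive semidefinite, then $B=A\Psi$ for a contractive multiplier $\Psi:\Hs_s\to\Hs_s\otimes\C^q$.
\end{thm}

\begin{thm}[Kato \cite{K}]\label{kato}
If $S$ is a square matrix with $S+S^*\ge0$ and $0\le\theta<1/2$, then $\|S^{*\theta}x\|\le C_\theta\|S^\theta x\|$ for all $x$, where $C_\theta$ depends only on $\theta$.
\end{thm}

Section \ref{results} presents and discusses the results, and Section \ref{proofs} proves them.

\section{Main results}\label{results}

Fix $s$, and write $k=k^s$ and $k_w=k(\cdot,w)$. For any function $F$ on $\Bd$, the formula $M_F^*k_w=\conj{F(w)}k_w$ defines an operator on the linear span $\K$ of the kernels. We say that $M_FM_{1/F}^*$ is bounded, with norm at most $K$, if
\begin{equation}\label{A2}
|\ip{M_{1/F}^*y}{M_F^*x}|\le K\|x\|\|y\|,\qquad x,y\in\K .
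\end{equation}
For an outer function $F$ and the space $H^2$, this says that the Riesz projection is bounded on $L^2(|F|^2)$. Boundedness of $M_F+M_F^*$ is likewise understood in the sense of forms on $\K$. The Herglotz class $\Po_s$ consists of the holomorphic $V$ with $\Re V>0$ for which $(V(z)+\conj{V(w)})k(z,w)$ is positive semidefinite. Equivalently, $\Re V>0$ and $(V-1)/(V+1)$ is a contractive multiplier.

Our first theorem extends Theorem \ref{classical} to the whole complete Pick range.

\begin{thmletter}\label{A}
Let $0\le s\le1$ and let $g$ be holomorphic in $\Bd$. The following are equivalent:
\begin{enumerate}[(i)]
\item $T_g$ is bounded on $\Hs_s$, and $1$ and $-1$ belong to $\rho(T_g)$,
\item $M_{e^g}M_{e^{-g}}^*$ is bounded on $\Hs_s$,
\item $e^g=\varphi V^\theta$, where $\varphi$ is invertible in $\M_s$, $V\in\Po_s$ and $0\le\theta<1/2$.
\end{enumerate}
\end{thmletter}

On the circle, the connection between the Helson--Szeg\H{o} theorem and lifting theorems is classical (see \cite{CS}). The usual arguments work with boundary values and outer functions. In their place we use Theorem \ref{leech} for a $2\times3$ matrix.

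Theorem \ref{A} gives an exact formula for the spectral radius $r(T_g)$ along each line through the origin, and a distance formula of Garnett--Jones type. Put
$$\vartheta(g)=\inf\{\theta\ge0:\ \Re g-\theta\log|V|\text{ is bounded for some }V\in\Po_s\}.$$

\begin{thmletter}\label{B}
Let $0\le s\le1$ and let $T_g$ be bounded on $\Hs_s$. Then
$$\max\{|\lambda|:\lambda\in\sigma(T_g)\cap\mathbb R\}=2\vartheta(g),$$
and
$$r(T_g)\le\inf_{h\in\M_s}\|T_g-T_h\|\le\pi e\,\big(\vartheta(g)+\vartheta(ig)\big)\le\pi e\; r(T_g).$$
\end{thmletter}

As in \cite{LM}, the parts of the spectrum on two perpendicular lines therefore decide whether $T_g$ is quasi-nilpotent. Combining Theorem \ref{B} with the example in \cite{LN}, we find the exact range of $s$ in which Theorem \ref{LMthm} has an analogue.

\begin{corletter}\label{cor}
Let $d\ge1$. If $0\le s\le1$, then a bounded operator $T_h$ on $\Hs_s$ is quasi-nilpotent if and only if it lies in the norm closure of $\{T_\varphi:\varphi\in\M_s\}$. In that case $\sigma(T_{g+h})=\sigma(T_g)$ for every bounded $T_g$. If $s>1$, there is a quasi-nilpotent $T_h$ on $\Hs_s$ outside this closure.
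\end{corletter}

In particular, for $d\ge2$ the analogue holds in the Drury--Arveson space and fails in the Hardy space of the ball.

Our last theorem describes the symbols themselves. A positive measure $\nu$ is a Carleson measure for $\Hs_s$ if $\Hs_s$ embeds boundedly in $L^2(\nu)$. We write $dv$ for volume measure.

\begin{thmletter}\label{C}
Let $0\le s\le1$, let $g$ be holomorphic in $\Bd$, and let $m$ be an integer with $s+2m>d$. The following are equivalent:
\begin{enumerate}[(i)]
\item $T_g$ is bounded on $\Hs_s$,
\item $|R^mg|^2(1-|z|^2)^{s+2m-d-1}dv$ is a Carleson measure for $\Hs_s$,
\item the Hankel form with symbol $g$ is bounded on $\Hs_s\times\Hs_s$,
\item $g=g_1+ig_2$, with $g_j$ holomorphic and $M_{g_j}+M_{g_j}^*$ bounded on $\Hs_s$.
\end{enumerate}
\end{thmletter}

For $H^2$ these are the theorems of Nehari, Fefferman and Fefferman--Stein. The equivalence of (i) and (ii) is standard, and the passage from (ii) to (iii) follows \cite{RS}. The main new assertions are that (iii) implies (ii) in the Drury--Arveson space, and that (i) implies (iv). As in \cite{MV}, we test the Hankel form on a potential and a quotient by that potential. The quotient has to be estimated without losing the cancellation in the kernel, and this is done in Lemma \ref{factor}.

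The constants in Theorem \ref{B} do not depend on the dimension. The proofs do use that $d$ is finite, because they differentiate until a Bergman space is reached.

\begin{problem*}
Do Theorems \ref{A} and \ref{B}, and the equivalence of (i), (iii) and (iv) in Theorem \ref{C}, hold in the Drury--Arveson space in infinitely many variables?
\end{problem*}

\section{Proofs}\label{proofs}

We begin with notation and standard facts, for which we refer to \cite{Z}. Norms and inner products without a subscript are taken in $\Hs_s$, and $f_r(z)=f(rz)$. If $k^\sigma=\sum c_n(\sigma)\ip zw^n$, then $c_n(\sigma)\simeq(n+1)^{\sigma-1}$ and $\|f\|_\sigma^2=\sum\|f^{[n]}\|_1^2/c_n(\sigma)$, where $f^{[n]}$ is the homogeneous part of degree $n$. So the spaces increase with $\sigma$, and
\begin{equation}\label{norms}
\|f\|_\sigma\simeq|f(0)|+\|Rf\|_{\sigma+2},\qquad
\|f\|_{\sigma+a}^2\simeq\int_0^1\|f_r\|_\sigma^2(1-r)^{a-1}dr\quad(a>0).
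\end{equation}
Let $d\mu=(1-|z|^2)^{-d-1}dv$. For $t>d$, the norm of $\Hs_t$ is that of $L^2(\omega_t)$, where $\omega_t$ is a constant multiple of $(1-|z|^2)^t\mu$. If $t=s+2m>d$, then $c_n(t)/c_n(s)$ is a product of $2m$ real linear functions of $n$. Hence there are real polynomials $p,q$ of degree $m$ such that
\begin{equation}\label{pairing}
\ip fh=\int p(R)f\;\conj{q(R)h}\,d\omega_t,\qquad f,h\in\Hs_s.
\end{equation}
We will use the quantities
$$\tau(z,\z)=\frac{1-|\z|^2}{|1-\ip z\z|}\le2,\qquad \Lambda(z,\z)=\frac{|1-\ip z\z|^2}{(1-|z|^2)(1-|\z|^2)}\ge1,$$
and the Forelli--Rudin estimate
\begin{equation}\label{FR}
\int\frac{(1-|\z|^2)^a}{|1-\ip z\z|^{a+b}}\,d\mu(\z)\lesssim(1-|z|^2)^{-b},\qquad a>d,\ b>0.
\end{equation}

Suppose that a bounded operator $S$ between two of our spaces never lowers the order of vanishing at $0$. Let $S_r$ be the average, against the Poisson kernel at $r$, of its conjugates by the rotations $z\mapsto e^{i\theta}z$. Then $\|S_r\|\le\|S\|$ and $S_rf_r=(Sf)_r$, as one checks on homogeneous polynomials. Consequently
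\begin{equation}\label{dil}
\|M_{\varphi_r}\|\le\|M_\varphi\|,\qquad\|T_{g_r}\|\le\|T_g\|,\qquad\|(I-T_{g_r})^{-1}\|\le\|(I-T_g)^{-1}\|.
\end{equation}
By \eqref{norms}, it follows that if $T_g$ is bounded on $\Hs_s$ and \eqref{LP} holds, then \eqref{LP} also holds with any $\sigma\ge s$ in place of $s$.

Let $\N_j$ be the space of multipliers from $\Hs_s$ to $\Hs_{s+2j}$. Thus $\N_0=\M_s$ and $\|T_g\|\simeq\|Rg\|_{\N_1}$. The next lemma is essentially known (see \cite{AHMR}).

\begin{lemma}\label{symbols}
Let $s\ge0$.
\begin{enumerate}[(a)]
\item Every $\varphi\in\N_j$ multiplies $\Hs_\sigma$ into $\Hs_{\sigma+2j}$ for $\sigma\ge s$, and $|\varphi(z)|\lesssim\|\varphi\|_{\N_j}(1-|z|)^{-j}$. Moreover, $\N_i\N_j\subset\N_{i+j}$ and $R\N_j\subset\N_{j+1}$, with the corresponding norm estimates.
\item Suppose that $R\varphi\in\N_{j+1}$ and, if $j=0$, that $\varphi$ is bounded. Then $\varphi\in\N_j$.
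\item If $T_g$ is bounded on $\Hs_s$, then $e^{-g}R^je^g\in\N_j$, and
\begin{equation}\label{star}
\|e^{-g}R^j(e^gu)\|_{\sigma+2j}\lesssim\|u\|_\sigma,\qquad\sigma\ge s.
\end{equation}
Also $\|e^g\|_{\M_s}\lesssim\|e^g\|_\infty$, and $|e^{g(z)-g(\z)}|\lesssim\Lambda(z,\z)^\beta$ for some $\beta$. The constants and $\beta$ depend on $g$ only through a bound for $\|T_g\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertion follows from \eqref{norms} and \eqref{dil}, and it gives the product rule. Applying $M_\varphi^*$ to a kernel, with $\sigma>0$, gives the pointwise bound. For the last inclusion, use $fR\varphi=R(\varphi f)-\varphi Rf$.

(b) We have $|\varphi(z)|\lesssim(1-|z|)^{-j}$, by integration if $j\ge1$. So $\varphi$ multiplies $\Hs_\sigma$ into $\Hs_{\sigma+2j}$ when $\sigma>d$. The identity $R(\varphi f)=\varphi Rf+fR\varphi$ passes this property from $\sigma+2$ to $\sigma$ as long as $\sigma\ge s$.

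(c) The functions $a_j=e^{-g}R^je^g$ satisfy $a_{j+1}=Ra_j+a_jRg$, so $a_j\in\N_j$. Leibniz's rule now gives \eqref{star}. Taking $s+2j>d$ in \eqref{star} gives the multiplier bound. Finally, $(1-|z|)Rg$ is bounded by (a). So $g$ is a Bloch function, and is Lipschitz for the Bergman distance, which is at most $\frac12\log4\Lambda$.
\end{proof}

\begin{lemma}\label{log}
If $\varphi$ is invertible in $\M_s$, then $\|T_{\log\varphi}\|\le\|\varphi\|_{\M_s}\|1/\varphi\|_{\M_s}$. If $V\in\Po_s$, then $\|T_{\log V}\|\le\pi e$.
\end{lemma}

\begin{proof}
Put $\|u\|_*^2=4\int_0^1\|u_r\|^2\log(1/r)\,dr/r$. Then $\|Rh\|_*=\|h-h(0)\|$, so $\|T_gf\|=\|fRg\|_*$. By \eqref{dil} we have $\|\varphi u\|_*\le\|\varphi\|_{\M_s}\|u\|_*$. The first claim follows from
$$2fR\log\varphi=\varphi^{-1}R(\varphi f)-\varphi R(f/\varphi).$$
For the second, take $\varphi=V^{i/\pi}$. Von Neumann's inequality gives $\|\varphi^{\pm1}\|_{\M_s}\le e^{1/2}$.
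\end{proof}

For $t=s+2m>d$ and $m\geq 1$, let $Q:L^2(\omega_t)\to\Hs_s$ be the adjoint of $R^m:\Hs_s\to L^2(\omega_t)$. Explicitly,
$$Q\psi(z)=\int\psi(\z)\,R^mk_\z(z)\,d\omega_t(\z).$$
Note that $Q\psi(0)=0$, and that $|R^jk_\z(z)|\lesssim|1-\ip z\z|^{-s-j}$ for $j\ge1$.

\begin{lemma}\label{schur}
Let $w>0$ satisfy $w(\z)\lesssim\Lambda(z,\z)^\beta w(z)$, and let $t=s+2m>d+2\beta$. Then, for compactly supported $\psi$,
$$\|w^{-1}R^mQ(w\psi)\|_{L^2(\omega_t)}\lesssim\|\psi\|_{L^2(\omega_t)}.$$
\end{lemma}

\begin{proof}
Transfer the operator to $L^2(\mu)$ by multiplying functions by $(1-|z|^2)^{t/2}$. Its kernel is then dominated by $\Lambda^{\beta-t/2}$. Since $t/2-\beta>d/2$, Schur's test applies with the function $(1-|z|^2)^{d/2}$, by \eqref{FR}.
\end{proof}

The next lemma is the heart of Theorem \ref{A}.

\begin{lemma}\label{HSlemma}
Let $0\le s\le1$, and suppose that a zero-free function $F$ satisfies \eqref{A2}. Then $F=\varphi V^{1/2}$, where $V\in\Po_s$ and $\|\varphi^{\pm1}\|_{\M_s}\le\sqrt{8K}$.
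\end{lemma}

\begin{proof}
Put $c=(2K)^{-1/2}$ and
$$A=\begin{pmatrix}1&1/(cF)&0\\-1&0&F/c\end{pmatrix},\qquad B=\begin{pmatrix}1\\1\end{pmatrix}.$$
The hypothesis of Theorem \ref{leech} says that
$$\|x+y\|^2\le\|x-y\|^2+2K\big(\|M_{1/F}^*x\|^2+\|M_F^*y\|^2\big),\qquad x,y\in\K.$$
This holds, because \eqref{A2} applied to $M_{1/F}^*x$ and $M_F^*y$ gives $|\ip xy|\le K\|M_{1/F}^*x\|\|M_F^*y\|$. So $A\Psi=B$ has a contractive solution. If $\psi$ is its first entry, then
$$\Psi=\big(\psi,\ cF(1-\psi),\ c(1+\psi)/F\big)^T.$$
The last two entries have no common zero, so $|\psi|<1$, and $V=(1+\psi)/(1-\psi)$ belongs to $\Po_s$.

Restrict $\Hs_s$ to an arbitrary finite subset of $\Bd$. It suffices to bound $FV^{-1/2}$ and its inverse on this quotient space. There all functions act as commuting diagonalizable matrices, and $\Psi$ is still contractive. Writing $h=(1-\psi)x$, we get
\begin{equation}\label{accretive}
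\Re\ip{Vh}h=\|x\|^2-\|\psi x\|^2\ge c^2\big(\|Fh\|^2+\|Vh/F\|^2\big).
\end{equation}
For $a>0$ we have $\|(a+V)h\|^2\ge4a\Re\ip{Vh}h$. Hence $\varphi_a=a^{1/2}F/(a+V)$ has multiplier norm at most $1/(2c)$. With $\chi(\z)=\z^{1/2}/(1+\z)$, a beta integral gives
$$FV^{-1/2}=\frac8\pi\int_0^\infty\chi(V/a)\,\varphi_a\,\chi(V/a)\,\frac{da}a.$$
For $\Re\z>0$ we have $\int_0^\infty|\chi(\z/a)|^2da/a\le\pi/2$. Von Neumann's inequality holds for Hilbert space valued functions, by the dilation theorem. Therefore
$$\int_0^\infty\|\chi(M_V/a)x\|^2\,\frac{da}a\le\frac\pi2\|x\|^2,$$
and the same is true of $M_V^*$. By the Cauchy--Schwarz inequality, $FV^{-1/2}$ has multiplier norm at most $2/c=\sqrt{8K}$. The substitution $h\mapsto h/V$ shows that \eqref{accretive} also holds for the pair $(1/F,1/V)$. This gives the same bound for $V^{1/2}/F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $g(0)=0$. Write $F=e^g$.

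\emph{(i) implies (ii).} By \eqref{dil}, the functions $g_r$ satisfy (i) with uniform bounds, and \eqref{A2} passes to pointwise limits. So we may assume that $F^{\pm1}$ are multipliers, provided that our estimates depend only on those bounds. Take $\beta$ from Lemma \ref{symbols}(c) and $t=s+2m>d+2\beta$. Applying \eqref{LP} to $\pm g$ at the levels $s,s+2,\dots,t-2$, we obtain
\begin{equation}\label{LPm}
\|F^{\pm1}h\|\lesssim|h(0)|+\|F^{\pm1}R^mh\|_t .
\end{equation}
In particular $\|1/F\|\lesssim1$. Let $h\in\Hs_s$. Then $|h(0)|=|\ip{M_F^*h}{1/F}|\lesssim\|M_F^*h\|$. Let $\psi$ be a compactly supported unit vector in $L^2(\omega_t)$, and put $u=Q(|F|\psi)$. By \eqref{LPm} and Lemma \ref{schur} we have $\|u/F\|\lesssim1$. Hence
$$\Big|\int|F|\psi\,\conj{R^mh}\,d\omega_t\Big|=|\ip uh|=|\ip{u/F}{M_F^*h}|\lesssim\|M_F^*h\|.$$
Taking the supremum over $\psi$ and using \eqref{LPm} again, we find that $\|Fh\|\lesssim\|M_F^*h\|$. The choice $h=M_{1/F}^*y$ gives (ii).

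\emph{(ii) implies (i).} Lemmas \ref{HSlemma} and \ref{log} show that $T_g$ is bounded. Condition (ii) is symmetric in $g$ and $-g$, so it suffices to show that $I-T_g$ is onto. That is, given a holomorphic $h$ with $FRh\in\Hs_{s+2}$, we must show that $Fh\in\Hs_s$.

Let $\Pi$ be the bounded operator defined by the form in \eqref{A2}. Then $\Pi^*k_z=\conj{F(z)}\,k_z/F$, so $k_z/F\in\Hs_s$. By \eqref{star} for $-g$, we have $FR^jh\in\Hs_{s+2j}$ for every $j\ge1$. The functions $F^{\pm1}$ and $Rh$ grow at most like a power of $1/(1-|z|)$, and hence so does $Fh$. We may therefore fix $t=s+2m>d$ so large that $Fh\in\Hs_t$. With $p,q$ as in \eqref{pairing}, it follows that $Fq(R)h\in L^2(\omega_t)$. By \eqref{star} and the Cauchy--Schwarz inequality,
$$\ell(u)=\int p(R)(Fu)\,\conj{q(R)h}\,d\omega_t$$
is a bounded functional on $\Hs_s$, say $\ell(u)=\ip ux$. Since $1/F\in L^2(\omega_t)$, we have $q(R)h\in L^1(\omega_t)$. So we may integrate the homogeneous expansion of $p(R)k_z$ term by term, which gives $\ell(k_z/F)=\conj{h(z)}$. Thus
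$$F(z)h(z)=\ip x{\Pi^*k_z}=(\Pi x)(z),$$
and $Fh\in\Hs_s$.

\emph{(i) implies (iii).} The resolvent set is open, so $(1+\varepsilon)g$ satisfies (i), and hence (ii), for some $\varepsilon>0$. Put $\theta=1/(2+2\varepsilon)$. Lemma \ref{HSlemma} gives $V\in\Po_s$ such that $G=g-\theta\log V$ has bounded real part. The operator $T_G$ is bounded by Lemma \ref{log}, so $e^{\pm G}\in\M_s$ by Lemma \ref{symbols}(c).

\emph{(iii) implies (ii).} Let $S$ be the restriction of $M_V^*$ to the span of finitely many kernels. Then $S$ is invertible and $S+S^*\ge0$. By Theorem \ref{kato},
$$|\ip{S^{-\theta}y}{S^\theta x}|\le C_\theta\|x\|\|y\|.$$
Replacing $x$ by $M_\varphi^*x$ and $y$ by $M_{1/\varphi}^*y$ gives \eqref{A2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $V\in\Po_s$ and $a>0$. By Lemmas \ref{symbols}(c) and \ref{log}, $e^{g/a}V^{-\theta}$ is an invertible multiplier if and only if $\Re g-a\theta\log|V|$ is bounded. So Theorem \ref{A} says that $a$ and $-a$ both belong to $\rho(T_g)$ if and only if $2\vartheta(g)<a$. This proves the first formula, and the last inequality follows from it.

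If $h\in\M_s$ and $\lambda\ne0$, then $e^{\pm h/\lambda}$ are multipliers of both $\Hs_s$ and $\Hs_{s+2}$. Hence \eqref{LP} holds for $g/\lambda$ if and only if it holds for $(g-h)/\lambda$, and
\begin{equation}\label{invariance}
\sigma(T_{g-h})=\sigma(T_g),\qquad h\in\M_s.
\end{equation}
This is the argument behind Theorem B of \cite{LM}. It gives $r(T_g)\le\|T_g-T_h\|$.

For the middle inequality, suppose that $\Re g-\theta_1\log|V_1|$ and $\Re(ig)-\theta_2\log|V_2|$ are bounded, where $V_1,V_2\in\Po_s$. The functions $\log V_j$ have bounded imaginary parts, so
$$h=g-\theta_1\log V_1+i\theta_2\log V_2$$
is bounded. By Lemma \ref{log}, $\|T_g-T_h\|\le\pi e(\theta_1+\theta_2)$. In particular $T_h$ is bounded, and $h\in\M_s$ by Lemma \ref{symbols}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $s\le1$, the characterization follows from Theorem \ref{B}. Let $T_h$ be quasi-nilpotent and $\lambda\in\rho(T_g)$. Choose $\varphi\in\M_s$ with $\|T_{h-\varphi}\|$ so small that $\lambda\in\rho(T_{g+h-\varphi})$. Then $\lambda\in\rho(T_{g+h})$ by \eqref{invariance}. The reverse inclusion follows by symmetry.

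Now let $s>1$. By Theorem 1.4 of \cite{LN}, there is a Bloch function $h_0$ on $\D$ which is not in the Bloch closure of $H^\infty$, and which satisfies
$$|h_0(z)-h_0(\z)|\le C_\varepsilon+\varepsilon\log\Lambda(z,\z)\qquad\text{for every }\varepsilon>0.$$
Let $\sigma>1$ and $\lambda\neq0$. This estimate shows that the weight $(1-|z|^2)^{\sigma-2}|e^{2h_0/\lambda}|$ is integrable, and that its arithmetic and geometric means over Carleson squares are comparable. By the resolvent criterion of \cite{AC,APR}, quoted as Theorem 1.2 in \cite{LM}, $T_{h_0}$ is quasi-nilpotent on each Bergman space $\Hs_\sigma(\D)$.

Put $h(z)=h_0(z_1)$. Expanding in the monomials $z_2^{\alpha_2}\cdots z_d^{\alpha_d}$ splits $\Hs_s$ into an orthogonal sum of copies of $\Hs_{s+a}(\D)$, where $a=|\alpha|$. On such a summand, $T_h$ acts as
$$f\mapsto(R+a)^{-1}(fRh_0)=z^{-a}T_{h_0}(z^af).$$
This operator is similar to a restriction of $T_{h_0}$, so it is quasi-nilpotent. Multiplication by $Rh_0$ maps $\Hs_{s+a}(\D)$ into $\Hs_{s+a+2}(\D)$ with norm $O(1)$ as $a\to\infty$. Testing on monomials shows that $(R+a)^{-1}$ maps back with norm $O(1/a)$. So the norms of the summands tend to zero, and $T_h$ is quasi-nilpotent.

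By Lemma \ref{symbols}(a), $(1-|z|)|R(h-\varphi)(z)|\lesssim\|T_h-T_\varphi\|$. If the right-hand side could be made arbitrarily small with $\varphi\in\M_s$, then restriction to the first coordinate axis would put $h_0$ in the Bloch closure of $H^\infty$.
\end{proof}

From now on $0\le s\le1$. The proof of Theorem \ref{C} requires three more lemmas. The first provides a holomorphic majorant for the radial maximal function. The use of $\Re k$ in the Drury--Arveson space goes back to Arcozzi, Rochberg and Sawyer \cite{ARS}, and a potential theory for that space is developed in \cite{CH}. We combine $\Re k$ with the classical $TT^*$ argument for maximal functions and with Rubio de Francia's iteration.

\begin{lemma}\label{majorant}
Let $G=(G_j)$ be a nonzero element of $\Hs_s\otimes\ell^2$. There is $W\in\Po_s\cap\Hs_s$ with $\|W\|\le16\|G\|$ such that
$$\|G(rz)\|_{\ell^2}\le\Re W(z),\qquad|W(rz)|\le16\Re W(z)\qquad(z\in\Bd,\ 0\le r\le1).$$
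\end{lemma}

\begin{proof}
Write $1-1/k(z,w)=\ip{b(z)}{b(w)}$, where $b$ takes values in the open unit ball of $\ell^2$. The row $b$ is a contractive multiplier, so $\ip{b(\cdot)}{b(w)}$ has multiplier norm less than $1$. Hence $k_w\in\Po_s$, and in particular $\Re k>0$.

Fix finitely many pairs $(z_i,r_i)\in\Bd\times[0,1]$, and put $\gamma_i=\|G(r_iz_i)\|_{\ell^2}$. Let $U$ be the function of least norm with $\Re U(z_i)\ge\gamma_i$ for all $i$. By the Lagrange multiplier rule for linear inequalities,
$$U=\sum\lambda_ik_{z_i},\qquad\lambda_i\ge0,\qquad\|U\|^2=\sum\lambda_i\gamma_i.$$
Put $U'=\sum\lambda_ik_{r_iz_i}$. For real unit vectors $e_i\in\ell^2$,
$$\Big\|\sum\lambda_ik_{r_iz_i}\otimes e_i\Big\|^2=\sum_{i,j}\lambda_i\lambda_j\ip{e_i}{e_j}\Re k(r_iz_i,r_jz_j)\le\|U'\|^2.$$
Choose $e_i$ first in the direction of $\Re G(r_iz_i)$ and then in that of $\Im G(r_iz_i)$. Pairing with $G$, we obtain $\sum\lambda_i\gamma_i\le2\|G\|\|U'\|$.

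By Harnack's inequality, a positive harmonic function $u$ on $\D$ satisfies $u(a)\le2u(r)$ when $r^2\le a\le r<1$. Taking $a=r_ir_j$ and $r=\min(r_i,r_j)$, we get
$$\Re k(r_iz_i,r_jz_j)\le2\Re k(r_iz_i,z_j)+2\Re k(z_i,r_jz_j).$$
(This is trivial if $r=1$.) Summing gives $\|U'\|^2\le4\Re\ip{U'}U$. Hence $\|U'\|\le4\|U\|$ and $\|U\|\le8\|G\|$.

By weak compactness, there is $W_0$ with $\|W_0\|\le8\|G\|$ and $\Re W_0(z)\ge\|G(rz)\|_{\ell^2}$ for all $z$ and $r$. It is a pointwise limit of nonnegative combinations of kernels, and its real part is not identically zero, so $W_0\in\Po_s$. Let $W_{j+1}$ be obtained from $W_j$ as $W_0$ was obtained from $G$. Then $W=\sum_{j\ge0}16^{-j}W_j$ has the required properties.
\end{proof}

The second lemma measures how far $f$ can exceed its radial maximal function at nearby points. Put $n=d+1$.

\begin{lemma}\label{osc}
Let $f\in\Hs_s$ and $N\ge3n$, and suppose that $\Phi(z)\ge|f(rz)|$ for $0\le r\le1$. There is a function $a$ with $\int|a(\eta)|^2(1-|\eta|^2)^sd\mu(\eta)\lesssim\|f\|^2$ such that
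$$\int\big(|f(\z)|-\Phi(z)\big)_+^2\,\tau(z,\z)^Nd\mu(\z)\lesssim\int|a(\eta)|^2\tau(z,\eta)^nd\mu(\eta),\qquad z\in\Bd.$$
\end{lemma}

\begin{proof}
Let $D$ multiply the homogeneous part of degree $j$ by $c_j(2n-s)/c_j(n)$. Then $\|Df\|_{2n-s}\simeq\|f\|$. Apply $D^{-1}$ to the reproducing formula for $Df$ in the Bergman space $\Hs_{2n-s}$. This gives
$$f(w)=\int a(\eta)\Big(\frac{1-|\eta|^2}{1-\ip w\eta}\Big)^nd\mu(\eta),$$
where $a$ is a constant multiple of $(1-|\eta|^2)^{n-s}Df$. This function satisfies the stated bound.

Let $\xi$ and $\eta'$ be the images of $\z$ and $\eta$ under the involutive automorphism of $\Bd$ which exchanges $0$ and $w$. The standard identities for that automorphism give $1-|\xi|^2=1/\Lambda(\z,w)$ and
$$\frac{1-\ip w\eta}{1-\ip\z\eta}=1+\frac{\ip\xi{\eta'-w}}{1-\ip\xi{\eta'}},\qquad|\eta'-w|^2\le2|1-\ip w{\eta'}|=2\tau(\eta,w).$$
Therefore
$$|f(\z)-f(w)|\lesssim\Lambda(\z,w)^n\int|a(\eta)|\,\tau(w,\eta)^n\tau(\eta,w)^{1/2}d\mu(\eta).$$
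By the Cauchy--Schwarz inequality and \eqref{FR},
$$|f(\z)-f(w)|^2\lesssim\Lambda(\z,w)^{2n}\int|a(\eta)|^2\tau(w,\eta)^n\tau(\eta,w)^{1/2}d\mu(\eta).$$

Now take $\delta=|1-\ip z\z|$ and $w=(1-\delta/2)z$. Then $|f(w)|\le\Phi(z)$, and
$$1-|w|\simeq\delta,\qquad|1-\ip w\eta|\simeq\delta+|1-\ip z\eta|,\qquad\Lambda(\z,w)\lesssim1/\tau(z,\z).$$
Since $N-2n\ge n$, the integrand on the left side of the lemma is at most a constant times
$$\tau(z,\z)^n\int|a(\eta)|^2\frac{(1-|\eta|^2)^n\,\delta^{1/2}}{(\delta+|1-\ip z\eta|)^{n+1/2}}\,d\mu(\eta).$$
The measure $\tau(z,\z)^nd\mu(\z)=\delta^{-d-1}dv(\z)$ has mass $O(1)$ on each set where $\delta$ lies between two consecutive powers of $2$. It remains to note that the sum of $\delta^{1/2}(\delta+x)^{-n-1/2}$ over dyadic $\delta$ is $O(x^{-n})$.
\end{proof}

\begin{lemma}\label{factor}
Let $t=s+2m$, where $m$ is sufficiently large in terms of $d$ and $s$. Let $f\in\Hs_s$ and $\psi\in L^2(\omega_t)$ be unit vectors, with $\psi$ compactly supported. Then $h=Q(|f|\psi)$ is a product of two functions in $\Hs_s$ of norm $O(1)$.
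\end{lemma}

\begin{proof}
We require that $N=s+m\ge3n$ and $t>d+2\beta$, where $\beta$ corresponds in Lemma \ref{symbols}(c) to the bound $\pi e$.

We first find a pointwise majorant of $h$. Apply Lemma \ref{majorant} to $f$, call the resulting function $U$, and put $\Phi=\Re U$. For $x,y>0$ we have
$$0\le x-y\min\Big(\frac xy,\frac yx\Big)\le2(x-y)_+,\qquad\min\Big(\frac xy,\frac yx\Big)=\int_{\mathbb R}\Big(\frac xy\Big)^{i\gamma}dP(\gamma),$$
where $dP=d\gamma/(\pi(1+\gamma^2))$. Insert this, with $x=|f(\z)|$ and $y=\Phi(z)$, in the integral defining $h(z)$. We obtain
$$h(z)=\int_{\mathbb R}\Phi(z)^{1-i\gamma}h_\gamma(z)\,dP(\gamma)+E(z),\qquad h_\gamma=Q(|f|^{i\gamma}\psi).$$
Here $\|h_\gamma\|\lesssim1$ uniformly in $\gamma$. With $b(\z)=(1-|\z|^2)^m\psi(\z)$, the error satisfies
$$|E(z)|\lesssim\int\big(|f(\z)|-\Phi(z)\big)_+|b(\z)|\,\tau(z,\z)^Nd\mu(\z).$$
Lemma \ref{osc} and the inequality $2xy\le x^2+y^2$ now give
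\begin{equation}\label{pointwise}
|h(z)|\lesssim|U(z)|^2+\int_{\mathbb R}|h_\gamma(z)|^2dP(\gamma)+\int\big(|a(\eta)|^2+|b(\eta)|^2\big)\tau(z,\eta)^nd\mu(\eta),
\end{equation}
where $\int(|a|^2+|b|^2)(1-|\eta|^2)^sd\mu\lesssim1$.

Now $\tau(z,\eta)^n=|\kappa_\eta(z)|^2$ for the holomorphic function
$$\kappa_\eta(z)=\Big(\frac{1-|\eta|^2}{1-\ip z\eta}\Big)^{n/2},$$
and $\|\kappa_\eta\|^2\lesssim(1-|\eta|^2)^s$ because $n>s$. Choosing orthonormal bases in $L^2(P)$ and $L^2(\mu)$, we can therefore write the right side of \eqref{pointwise} as $\|G(z)\|_{\ell^2}^2$, where $G\in\Hs_s\otimes\ell^2$ has norm $O(1)$. A second application of Lemma \ref{majorant} gives $W\in\Po_s$ with
$$\|W\|\lesssim1,\qquad|h|\lesssim|W|^2,\qquad|f|\le|W|,\qquad|W(rz)|\le16|W(z)|.$$

It remains to prove that $\|h/W\|\lesssim1$. Put $u_j=R^jh/W$. We claim that
\begin{equation}\label{uj}
\|u_j\|_{s+2j}\lesssim1,\qquad1\le j\le m.
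\end{equation}
For $j=m$, this is Lemma \ref{schur} for the weight $|W|$ and the function $|f|\psi/|W|$. That lemma applies by Lemmas \ref{log} and \ref{symbols}(c). These two lemmas and \eqref{dil} also show that the bounded functions $W_r/W_\varrho$, $0<r\le\varrho<1$, have multiplier norm $O(1)$. For $1\le j<m$ we have
$$(u_j)_\varrho=\int_0^\varrho\frac{W_r}{W_\varrho}\,(u_{j+1})_r\,\frac{dr}r,\qquad\text{so}\qquad\|(u_j)_\varrho\|\lesssim\int_0^\varrho\|(u_{j+1})_r\|\,\frac{dr}r.$$
Since $u_{j+1}(0)=0$, Hardy's inequality and \eqref{norms} give
$$\|u_j\|_{s+2j}^2\lesssim\int_0^1\frac{\|(u_{j+1})_r\|^2}{r^2}(1-r)^{2j+1}dr\lesssim\|u_{j+1}\|_{s+2j+2}^2.$$
This proves \eqref{uj} by downward induction.

Finally, $a_j=WR^j(1/W)$ has norm $O(1)$ in $\N_j$ by Lemma \ref{symbols}(c), and
$$R^m(h/W)=\sum_{j=0}^m\binom mj a_{m-j}u_j.$$
The terms with $j\ge1$ have norm $O(1)$ in $\Hs_t$, by \eqref{uj} and Lemma \ref{symbols}(a). The remaining term satisfies $|a_mu_0|\lesssim|a_mW|$, and $a_mW$ has norm $O(1)$ in $L^2(\omega_t)$. Since $h(0)=0$, we conclude from \eqref{norms} that $\|h/W\|\lesssim1$.
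\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Condition (i) says that $Rg\in\N_1$, and (ii) says that $R^mg\in\N_m$. These are equivalent by Lemma \ref{symbols}. In particular (ii) does not depend on $m$, so we may take $m$ large. Put $t=s+2m$. Note also that (i) implies $g\in\N_1$, by Lemma \ref{symbols}(b).

\emph{(iii) implies (ii).} Since $\ip{f_1f_2}{g_r}=\ip{(f_1)_r(f_2)_r}g$, the forms with symbols $g_r$ are uniformly bounded. For $r<1$, the functional $\ip\cdot{g_r}$ is continuous under locally uniform convergence, so the bound holds for all $f_1,f_2\in\Hs_s$. For $f$ and $\psi$ as in Lemma \ref{factor}, we get
$$\Big|\int|f|\psi\,\conj{R^mg_r}\,d\omega_t\Big|=|\ip{Q(|f|\psi)}{g_r}|\lesssim1.$$
Take the supremum over $\psi$ and let $r\to1$. Fatou's lemma gives $\int|f|^2|R^mg|^2d\omega_t\lesssim1$, which is (ii).

\emph{(i) implies (iii).} Assume that $s+m>d$. By \eqref{pairing}, $\ip{f_1f_2}g$ is a linear combination of the integrals of $R^if_1\,R^jf_2\,\conj{q(R)g}$ against $\omega_t$, where $i+j\le m$. By symmetry we may assume that $i\le j$, so that $t-2i>d$. Since $q(R)g\in\N_m$, the Cauchy--Schwarz inequality bounds such an integral by a constant times
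$$\|R^if_1\,q(R)g\|_{t+2i}\,\|R^jf_2\|_{t-2i}\lesssim\|f_1\|\|f_2\|.$$

\emph{(i) implies (iv).} By Theorem \ref{B}, there are $\theta\ge0$ and $V\in\Po_s$ such that $g_1=g-\theta\log V$ has bounded real part. So does $g_2=-i\theta\log V$, and $g=g_1+ig_2$. Let $G$ be $g_1$ or $g_2$. Then $T_G$ is bounded by Lemma \ref{log}. By \eqref{dil}, the norms of $G_r$ in $\N_1$ and of $R^iG_r$ in $\N_i$, $1\le i\le m$, are bounded uniformly in $r<1$.

Expand $\ip{G_rf}f$ by \eqref{pairing} and Leibniz's rule. Every term in which $G_r$ is differentiated is $O(\|f\|^2)$. So is the integral of $G_rR^if\,\conj{R^jf}$ when $l=\min(i,j)<m$, because $\|G_rR^lf\|_t\lesssim\|f\|$. The only other term is a real multiple of $\int G_r|R^mf|^2d\omega_t$, and its real part is $O(\|f\|^2)$. Thus $M_{G_r}+M_{G_r}^*$ is bounded uniformly in $r$. Letting $r\to1$ in the corresponding forms on $\K$ gives (iv).

\emph{(iv) implies (i).} If $C$ is large, then $C\pm g_j\in\Po_s$. By von Neumann's inequality, $e^{\pm g_j}\in\M_s$. Lemma \ref{log} shows that $T_{g_1}$ and $T_{g_2}$ are bounded.
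\end{proof}

\end{document}
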